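\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Car}{\mathcal{C}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Nm}{\operatorname{Nm}}

\begin{document}

\title[$C_{n,n-1}$ by the Cartier operator]{The subadditivity of the Kodaira Dimension in Relative Dimension One by Fixed Points of the Cartier Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen and Zhang proved that $\kappa(X)\geq\kappa(Z)+\kappa(F)$ for every separable fibration $X\to Z$ of relative dimension one between smooth projective varieties in characteristic $p$, where $\kappa(F)$ is computed on the normalization of the geometric generic fiber. We give a short proof that uses no alterations, stable reduction, moduli spaces or positivity theorems. A dimension count produces pluricanonical forms on the fiber that solve fixed point equations for the Cartier operator, and the equations force their norms to be regular on $X$. The same argument proves subadditivity in any relative dimension when $F$ has a smooth projective model of general type.
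\end{abstract}

\maketitle

\section{Introduction}

Iitaka predicted how the Kodaira dimension behaves in a fiber space.

\begin{Conjecture}[$C_{n,m}$]
If $f:X\to Z$ is a surjective morphism with connected fibers between smooth complex projective varieties of dimensions $n$ and $m$, with geometric generic fiber $F$, then $\kappa(X)\geq\kappa(Z)+\kappa(F)$.
\end{Conjecture}

Two classical cases are relevant here:
\begin{itemize}
\item[(1)] $F$ is a curve, settled by Viehweg (\cite{Vi77});
\item[(2)] $F$ has maximal Kodaira dimension, settled by Koll\'ar (\cite{Ko}).
\end{itemize}
A proof of the whole conjecture was recently announced in \cite{Op}.

From now on $k$ is an algebraically closed field of characteristic $p>0$. A \emph{separable fibration} is a projective morphism of varieties $f:X\to Z$ with $f_*\mathcal O_X=\mathcal O_Z$, such that $k(X)/k(Z)$ is separable and $k(Z)$ is algebraically closed in $k(X)$. Its geometric generic fiber $F$ is integral but may be singular. We write $\kappa(F)$ for the Kodaira dimension of a smooth projective model of $F$; for a curve, this model is the normalization.

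Our purpose is to give a simple proof of the following theorem.

\begin{Theorem}[Chen--Zhang, \cite{CZ} Theorem 1.2]\label{T:curves}
For a separable fibration $f:X\to Z$ of smooth projective varieties over $k$ with $\dim X=\dim Z+1$, one has
$$\kappa(X)\geq\kappa(Z)+\kappa(F).$$
\end{Theorem}

The proof makes little use of the dimension of $F$. It also gives the analogue of case (2) in characteristic $p$, which appears to be new.

\begin{Theorem}\label{T:general}
Let $f:X\to Z$ be a separable fibration of smooth projective varieties over $k$. If $F$ is birational to a smooth projective variety of general type, then
$$\kappa(X)\geq\kappa(Z)+\dim F.$$
\end{Theorem}

The only earlier proof of Theorem \ref{T:curves} in full generality that we know is the one in \cite{CZ}. It alters $f$ into a family of stable curves by de Jong's theorems, applies Keel's bigness theorem over the moduli space, and returns to $X$ by Grothendieck duality for a non-flat base change. Frobenius methods have given subadditivity over special bases. Patakfalvi (\cite{Pa18}) treats $Z$ of general type when the Hasse--Witt matrix of $F$ is not nilpotent. Ejiri (\cite{Ej17}) treats $Z$ of general type or an elliptic curve, under hypotheses on the canonical ring of $F$ that hold for smooth curves of genus at least two.

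Here is the idea of our proof. Let $\Car$ be the Cartier operator of the normalization of $F$. If the genus is at least two, we find a basis $s_1,\dots,s_N$ of the $m$-canonical forms on this curve with
\begin{equation}\label{E:fixed}
s_i=\Car^e\bigl(Q_i(s_1,\dots,s_N)\bigr),\qquad i=1,\dots,N,
\end{equation}
where the $Q_i$ are polynomials of degree $a<p^e$ \emph{with coefficients in $k$}. Along a divisor of $X$ that does not dominate $Z$, applying $Q_i$ multiplies the order of a denominator by $a$, and applying $\Car^e$ divides it by $p^e$. So the $s_i$ have no pole there, however bad the fibers of $f$ are. Their norms are the required sections of powers of $\omega_{X/Z}$. In genus one we use logarithmic forms, which satisfy $\Car(s)=s$. Apart from basic algebra and the Cartier operator, the proof of Theorem \ref{T:curves} needs only Serre vanishing and the projective normality of curves of large degree.

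Several ingredients come from earlier work. Lemma \ref{L:stable} is the relative trace of Frobenius used in \cite{Pa18,Ej17}, written in coordinates. Composing this trace with multiplication of sections, to get a bound that improves itself, is Ejiri's technique (\cite{Ej17}, \cite{Ej22} Section 3), and it goes back to arguments of Viehweg and Popa--Schnell (\cite{Vi83,PS}). There it yields sections after a twist by an ample bundle on the base. Our new step is to solve the exact equations (\ref{E:fixed}), which removes the twist. This is Lemma \ref{L:fixed}, a nonlinear variant of the Hasse--Witt--Lang theorem that a Frobenius-linear bijection has a basis of fixed vectors (cf.\ \cite{La}). Over $\mathbb C$, Fu and Xiao (\cite{FX}) reprove case (2) using an analogous fixed point equation for Hermitian metrics.

\section{Preliminaries and Notations}\label{S:prelim}

\textbf{Notations and assumptions:}
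\begin{itemize}
\item $f:X\to Z$ is as in Theorem \ref{T:curves}, and $\omega_{X/Z}=\omega_X\otimes f^*\omega_Z^{-1}$;
\item $K=k(Z)$, $E=k(X)$, and $L$ is an algebraic closure of $K$;
\item $C$ is the normalization of $F$, a smooth projective curve over $L$ with function field $E_L=E\otimes_KL$;
\item $\Omega=\Omega_{E_L/L}=\Omega_{E/K}\otimes_EE_L$. An \emph{$m$-form} is an element of $\Omega^{\otimes m}$. It is \emph{regular} if it lies in $H^0(C,\omega_C^m)$.
\end{itemize}
Since $E/K$ is separable, the wedge product with top forms of $Z$ identifies $\Omega_{E/K}$ with the space of rational sections of $\omega_{X/Z}$.

\subsection{The Cartier operator}\label{S:Cartier}
Let $Y$ be a smooth variety of dimension $r$ over an algebraically closed field of characteristic $p$. There is an additive operator $\Car_Y$ on rational $r$-forms such that, for every separating transcendence basis $t_1,\dots,t_r$ of the function field,
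\begin{equation}\label{E:Cartier}
\Car_Y\Bigl(\sum_{I\in\{0,\dots,p-1\}^r}h_I^p\,t^I\,dt\Bigr)=h_{(p-1,\dots,p-1)}\,dt,\qquad dt=dt_1\wedge\dots\wedge dt_r
\end{equation}
(\cite{Ca}, \cite{BK} Section 1.3). Write $q=p^e$. The formula has these standard consequences.
\begin{itemize}
\item[(a)] $\Car_Y^e(h^q\alpha)=h\,\Car_Y^e(\alpha)$, and $\Car_Y$ fixes $dt/(t_1\cdots t_r)$.
\item[(b)] $\Car_Y$ induces a surjection $\mathrm{Fr}_*\omega_Y\to\omega_Y$, where $\mathrm{Fr}$ is the absolute Frobenius. Call its kernel $\mathcal B_Y$.
\item[(c)] If $M$ is a line bundle with $H^1(Y,\mathcal B_Y\otimes M^n)=0$ for all $n\geq1$, then $\Car_Y^e:H^0(\omega_Y\otimes M^q)\to H^0(\omega_Y\otimes M)$ is surjective. Indeed, twist (b) by $M,M^p,\dots,M^{q/p}$, take sections and compose.
\end{itemize}

Put $\Car=\Car_C$. Given $m\geq1$ prime to $p$, we choose $q$ and define $a$ by
\begin{equation}\label{E:exponents}
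q=p^e>1,\qquad q\equiv1\pmod m,\qquad a=q-\frac{q-1}{m}.
\end{equation}
Then $1\leq a<q$ and $am=1+q(m-1)$. By (a) there is a well defined map
$$\Car^e:\Omega^{\otimes am}\to\Omega^{\otimes m},\qquad \alpha\beta^q\mapsto\Car^e(\alpha)\beta\quad(\alpha\in\Omega,\ \beta\in\Omega^{\otimes(m-1)}).$$

\subsection{Integral forms}
Let $D\subset X$ be a prime divisor with generic point $\xi$. We call $D$ \emph{horizontal} if it dominates $Z$, and \emph{vertical} otherwise. Put $A=\mathcal O_{X,\xi}$ and $R=\mathcal O_{Z,f(\xi)}$, and let $\theta\in\Omega_{E/K}$ generate $\omega_{X/Z}$ at $\xi$. Let $\bar R$ be the integral closure of $R$ in $L$, and let $B\subset E_L$ be the ring generated by $A$ and $\bar R$. It is integral over $A$.

\begin{Definition}
An $m$-form $s$ is \emph{integral along $D$} if $s/\theta^m$ is integral over $A$. It is \emph{integral} if this holds for every prime divisor $D\subset X$.
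\end{Definition}

Integrality along $D$ is preserved by products and by $k$-linear combinations.

\begin{Lemma}\label{L:stable}
We have $\Car(B\theta)\subset B\theta$. Hence $\Car^e(B\theta^{am})\subset B\theta^m$ for $m,q,a$ as in (\ref{E:exponents}).
\end{Lemma}

\begin{proof}
Choose $z_1,\dots,z_d\in R$ whose differentials are a basis of $\Omega_{R/k}$, and a separating element $t$ of $E/K$. Then $(t,z)$ is a separating transcendence basis of $E/k$. For $h\in E$, the form $h\,dt$ lies in $A\theta$ exactly when $h\,dt\wedge dz$ is regular at $\xi$. Take such an $h$ and write $h=\sum h_{i,J}^p\,t^iz^J$, with $h_{i,J}\in E$ and all exponents in $\{0,\dots,p-1\}$. Put $J'=(p-1,\dots,p-1)-J$. Formula (\ref{E:Cartier}), on $X$ and on $C$, gives
$$h_{p-1,J}\,dt\wedge dz=\Car_X(z^{J'}h\,dt\wedge dz),\qquad \Car(h\,dt)=\sum_Jz^{J/p}\,h_{p-1,J}\,dt.$$
By (b), the first identity shows that $h_{p-1,J}\,dt\in A\theta$. The second then shows that $\Car(A\theta)\subset B\theta$. As $\bar R$ is closed under $p$-th roots, the lemma follows from (a).
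\end{proof}

The next statement is the classical inclusion of $\omega_C$ in the dualizing sheaf of $F$. Lemma \ref{L:stable} gives it without duality.

\begin{Proposition}\label{P:horizontal}
A regular $m$-form is integral along every horizontal divisor.
\end{Proposition}

\begin{proof}
Here $R=K$, so $B=A\otimes_KL$ is the semilocal ring of $F$ at finitely many closed points. Its normalization $\tilde B$ is the semilocal ring of $C$ at the points above them. Choose $t\in\tilde B$ that is a uniformizer at each of these points. The conductor of $\tilde B/B$ is a nonzero ideal of $\tilde B$, so it contains a power of $t$. Thus $t^{q-1}dt\in B\theta$ for large $q=p^e$, and
$$dt=\Car^e(t^{q-1}dt)\in B\theta$$
by (a) and Lemma \ref{L:stable}. A regular $m$-form therefore lies in $\tilde B\,(dt)^m\subset\tilde B\,\theta^m$, and $\tilde B$ is integral over $A$.
\end{proof}

\begin{Proposition}\label{P:vertical}
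Let $m,q,a$ be as in (\ref{E:exponents}). Suppose that $m$-forms $s_1,\dots,s_N$, not necessarily regular, satisfy (\ref{E:fixed}) with $Q_i\in k[T_1,\dots,T_N]$ homogeneous of degree $a$. Then each $s_i$ is integral along every vertical divisor.
\end{Proposition}

\begin{proof}
Since $D$ is vertical, some nonzero $c_0\in R$ vanishes on $D$, and then $E=A[1/c_0]$. Also $L=K\bar R$. Hence there is a nonzero $c\in R$ with $cs_i\in B\theta^m$ for all $i$.

Put $\rho=a/q<1$. If $b\in L$ satisfies $bs_i\in B\theta^m$ for all $i$, then so does $b^\rho$, because
$$b^\rho s_i=\Car^e\bigl(Q_i(bs_1,\dots,bs_N)\bigr)\in\Car^e(B\theta^{am})\subset B\theta^m.$$
Thus $c^{\rho^n}s_i\in B\theta^m$ for all $n\geq0$. Let $v:E_L^*\to\mathbb Q$ be any valuation extending $\operatorname{ord}_D$. It is nonnegative on $B$, so $v(s_i/\theta^m)\geq-\rho^nv(c)$. Letting $n\to\infty$ gives $v(s_i/\theta^m)\geq0$. As this holds for every such $v$, the element $s_i/\theta^m$ is integral over $A$.
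\end{proof}

\subsection{Kodaira dimension}
Let $Y$ be a smooth projective variety over $k$ with $\kappa(Y)\geq0$. The ratios of pluricanonical sections of equal degree form a subfield $I_Y\subset k(Y)$, of transcendence degree $\kappa(Y)$ over $k$. We pass from $C$ to $X$ by the usual norm argument for finite covers (cf.\ \cite{Ii} Theorem 10.5).

\begin{Proposition}\label{P:norm}
Let $s_1,\dots,s_N$ be integral $m$-forms with $m\geq1$ and $s_1\neq0$. Let $\delta$ be the transcendence degree of $L(s_2/s_1,\dots,s_N/s_1)$ over $L$. Then $\kappa(X)\geq\kappa(Z)+\delta$.
\end{Proposition}

\begin{proof}
Fix $0\neq\theta\in\Omega_{E/K}$. The $s_i/\theta^m$ generate a finite extension $E'/E$, say of degree $n$. For $s$ in the $k$-span of the $s_i$, put
$$\Nm(s)=N_{E'/E}(s/\theta^m)\,\theta^{mn}.$$
This rational section of $\omega_{X/Z}^{mn}$ does not depend on $\theta$. The norm of an element integral over $A$ lies in $A$, whether or not $E'/E$ is separable. So $\Nm(s)$ has no pole along any prime divisor, and it is a global section.

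We may assume that $\kappa(Z)\geq0$. For $\tau,\tau'\in H^0(Z,\omega_Z^j)$ with $j\geq1$ and $\tau\neq0$,
$$\Nm(s)\Nm(s_1)^{j-1}f^*(\tau'\tau^{mn-1})\in H^0(X,\omega_X^{jmn}).$$
Hence $\kappa(X)\geq0$, and $I_X$ contains $I_Z$ and all ratios $\Nm(s)/\Nm(s_1)$. Let $\chi_i$ be the characteristic polynomial of $s_i/s_1$ for the extension $E'/E$. For every $\lambda\in k$,
$$\chi_i(\lambda)=\Nm(\lambda s_1-s_i)/\Nm(s_1)\in I_X.$$
By interpolation $\chi_i$ has coefficients in $I_X$, so $s_i/s_1$ is algebraic over $I_X$. Since $\delta$ of these ratios are algebraically independent over $L\supset I_Z$, the inequality follows.
\end{proof}

\subsection{A fixed point lemma}

\begin{Lemma}\label{L:fixed}
Let $V$ be an $L$-vector space of finite dimension $N\geq1$, and let $1\leq a<q=p^e$. Let $\phi:\Sym^aV\to V$ be additive and surjective, with $\phi(c^qw)=c\,\phi(w)$ for $c\in L$. Then there are a basis $s_1,\dots,s_N$ of $V$ and homogeneous $Q_1,\dots,Q_N\in k[T_1,\dots,T_N]$ of degree $a$ such that $s_i=\phi(Q_i(s_1,\dots,s_N))$ for all $i$.
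\end{Lemma}

\begin{proof}
Fix a basis $v_1,\dots,v_N$. Then $\phi(w)=\sum_j\ell_j(w)^{1/q}v_j$ for $L$-linear forms $\ell_j$. Let $P$ be the affine space over $L$ of $N$-tuples $(Q_i)$ of homogeneous polynomials of degree $a$. With $s_i=\sum_jx_{ij}v_j$, the equations to be solved are
\begin{equation}\label{E:system}
x_{ij}^q=\ell_j\bigl(Q_i(s_1,\dots,s_N)\bigr),\qquad 1\leq i,j\leq N.
\end{equation}
They define a closed subset $\Sigma\subset\mathrm{GL}_N\times P$. It is nonempty: take $s_i=v_i$ and use the surjectivity of $\phi$ to choose the $Q_i$. Since there are $N^2$ equations, $\dim\Sigma\geq\dim P$.

For fixed $(Q_i)$, the right sides of (\ref{E:system}) have degree less than $q$ in the $x_{ij}$. By induction on the degree, the quotient of $L[x_{ij}]$ by these equations is spanned by the monomials with all exponents less than $q$. So $\Sigma\to P$ has finite fibers. It is therefore dominant, and its image contains a nonempty open subset of $P$. As $k$ is infinite, this subset contains a point with coordinates in $k$.
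\end{proof}

\section{Proof of Theorem \ref{T:curves}}

Let $g$ be the genus of $C$. If $g=0$, there is nothing to prove.

\subsection{The case $g\geq2$}
Take $m$ large and prime to $p$, and $q,a$ as in (\ref{E:exponents}). Put $V=H^0(C,\omega_C^m)$, so that $N=\dim V\geq2$. Consider
$$\phi:\Sym^aV\longrightarrow H^0(C,\omega_C^{am})\xrightarrow{\ \Car^e\ }V.$$
The first map is surjective, because the section ring of a line bundle of degree at least $2g+1$ is generated in degree one (\cite{Mu}). The second is surjective by Serre vanishing and (c), with $M=\omega_C^{m-1}$.

By Lemma \ref{L:fixed}, $V$ has a basis $s_1,\dots,s_N$ satisfying (\ref{E:fixed}) with coefficients in $k$. These forms are integral by Propositions \ref{P:horizontal} and \ref{P:vertical}. The function $s_2/s_1$ is not constant on $C$, so Proposition \ref{P:norm} gives $\kappa(X)\geq\kappa(Z)+1$.

\subsection{The case $g=1$}
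Choose an origin $O\in C$, a torsion point $P\neq O$, and a Weierstrass coordinate $x$ with $x(P)=0$. In every characteristic, $x:C\to\mathbb P^1$ is the quotient by $\pm1$, and it is \'etale away from the $2$-torsion points. So $\alpha=dx/x$ is nonzero, and its divisor is supported on the finite group $G\subset C(L)$ generated by $P$ and the $2$-torsion points. Let $\alpha_\gamma$ be the translate of $\alpha$ by $\gamma$, and put
$$s=\prod_{\gamma\in G}\alpha_\gamma\in\Omega^{\otimes|G|}.$$
The divisor of $s$ is supported on $G$, is invariant under $G$, and has degree zero. Hence it is zero, and $s$ is regular. By Proposition \ref{P:horizontal}, $s$ is integral along horizontal divisors.

Each $\alpha_\gamma$ has the form $du/u$, so $\Car(\alpha_\gamma)=\alpha_\gamma$ by (a). Proposition \ref{P:vertical}, with $m=a=N=1$ and $q=p$, shows that $\alpha_\gamma$ is integral along vertical divisors. Thus $s$ is a nonzero integral form, and Proposition \ref{P:norm} gives $\kappa(X)\geq\kappa(Z)$. This completes the proof. \qed

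\begin{Remark}
For a surface $X$, Chen and Zhang add that $\kappa(F)$ may be replaced by the Iitaka dimension of the dualizing sheaf of $F$ (\cite{CZ} Theorem 1.3). This separate statement, whose analogue for normal varieties of higher dimension is false (\cite{CEKZ}), is read off from the classification of surfaces (\cite{BM}). We claim no improvement there, and only recall the argument. Assume $g(Z)\geq1$ and $p_a(F)\geq1$. Rational curves lie in fibers, so $X$ is not ruled and may be taken minimal. If $\kappa(X)=0$, then $K_X\equiv0$ gives $p_a(F)=1$, and $g(Z)=1$ because $X$ is abelian or has $b_1\leq2$. If $\kappa(X)=1$, then $X$ is fibered in curves of arithmetic genus one. They are fibers of $f$ or dominate $Z$, so $p_a(F)=1$ or $g(Z)=1$.
\end{Remark}

\section{Proof of Theorem \ref{T:general}}

Let $r=\dim F\geq1$, and let $Y$ be a smooth projective model of $F$ over $L$ with $\omega_Y$ big.

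\subsection{Integral forms in relative dimension $r$}
In Section \ref{S:prelim}, replace $C$ by $Y$, and replace $\Omega_{E/K}$ and $\Omega_{E_L/L}$ by their $r$-th exterior powers. The hypothesis $r=1$ entered only two proofs.

In Lemma \ref{L:stable}, let $t=(t_1,\dots,t_r)$ be a separating transcendence basis of $E/K$, and read the subscripts $i$ and $p-1$ as multi-indices. The proof is unchanged.

In Proposition \ref{P:horizontal}, $\tilde B$ is now the semilocal ring of the normalization of $F$ at finitely many points of codimension one. By the Chinese remainder theorem, choose a common uniformizer $t_1$, and $t_2,\dots,t_r\in\tilde B$ lifting a separating transcendence basis over $L$ of each residue field. Then $dt$ generates $\Omega^r_{\tilde B/L}$. The conductor contains a power of $t_1$, so $(t_1\cdots t_r)^{q-1}dt\in B\theta$ for large $q$, and applying $\Car^e$ gives $dt\in B\theta$. Since $Y$ is proper, the birational map extends to a morphism $\operatorname{Spec}\tilde B\to Y$. Hence a regular $m$-form on $Y$ lies in $\tilde B\,(dt)^m\subset\tilde B\,\theta^m$.

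Thus all results of Section \ref{S:prelim} hold for $Y$.

\subsection{Proof of Theorem \ref{T:general}}
Let $H_0$ be an ample line bundle on $Y$. Fujita's vanishing theorem (\cite{Fu}) gives $l>0$ such that $H^1(Y,\mathcal B_Y\otimes H_0^l\otimes H')=0$ for every nef line bundle $H'$. Let $H$ be a very ample power of $H_0$ whose section ring is generated in degree one, and for which $H\otimes\omega_Y^{-1}\otimes H_0^{-l}$ is nef. Then (c) applies to $M=H\otimes\omega_Y^{-1}$.

Since $\omega_Y$ is big, $\omega_Y^m\otimes H^{-1}$ has a nonzero section for all large $m$, by Kodaira's lemma. Choose such an $m$ prime to $p$, and write $H\cong\omega_Y^m(-\Gamma)$ with $\Gamma$ effective. Take $q,a$ as in (\ref{E:exponents}).

For a subspace $U\subset H^0(\omega_Y^m)$, let $U^a\subset H^0(\omega_Y^{am})$ be the image of $\Sym^aU$, and put $\Phi(U)=\Car^e(U^a)$. This is again a subspace of $H^0(\omega_Y^m)$, and $\Phi$ preserves inclusions. Let $W=H^0(\omega_Y^m(-\Gamma))$. Since $a<q$,
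$$W^a=H^0\bigl(\omega_Y^{am}(-a\Gamma)\bigr)\supset H^0\bigl(\omega_Y^{am}(-q\Gamma)\bigr)=H^0(\omega_Y\otimes M^q).$$
By (c), $\Phi(W)\supset H^0(\omega_Y\otimes M)=W$. So the chain $W\subset\Phi(W)\subset\Phi^2(W)\subset\cdots$ stops at a subspace $V\supset W$ with $\Phi(V)=V$.

Lemma \ref{L:fixed} gives a basis $s_1,\dots,s_N$ of $V$ satisfying (\ref{E:fixed}) with coefficients in $k$. These forms are integral by Propositions \ref{P:horizontal} and \ref{P:vertical}. As $V\supset W$ and $H$ is very ample, the ratios $s_i/s_1$ generate the function field of $Y$ over $L$. Proposition \ref{P:norm} gives $\kappa(X)\geq\kappa(Z)+r$. \qed

\end{document}
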